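\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On domains with algebraic Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge3$, be a domain which is the interior of its closure. We determine when the Dirichlet Green function of $\Omega$ is algebraic. For odd $n$, this happens exactly for the chambers of finite groups generated by reflections in spheres and hyperplanes. Thus, in $\R^3$ the method of images produces all such Green functions. For even $n$, there is exactly one more family. Its members are bounded by two spheres meeting at a rational multiple of $\pi$ and by mirrors orthogonal to both of them.
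\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$, $n\ge3$, and let $G(x,y)$ be its Green function for the Laplacian with the Dirichlet condition. We say that $G$ is \emph{algebraic} if
$$P\bigl(x,y,G(x,y)\bigr)=0$$
for some non-zero polynomial $P$. The problem treated here is to find all domains with this property. We assume throughout that $\Omega$ is the interior of its closure. This excludes slits and punctures, but imposes no smoothness or boundedness.

The Kelvin transform shows that the problem is M\"obius invariant. We therefore state the answer on the unit sphere $S^n\subset\R^{n+1}$, which we identify with $\R^n\cup\{\infty\}$, disregarding whether $\infty$ belongs to the domain. A \emph{chamber} is a component of the complement in $S^n$ of the mirrors of a finite reflection group in $O(n+1)$. Writing $\R^{n+1}=\C\times\R^{n-1}$, we call a \emph{rational lune} any domain
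\begin{equation}\label{lune}
\{(z,s)\in S^n:\ 0<\arg z<\theta,\ s\in C\},\qquad \theta\in\pi\Q\cap(0,2\pi),
\end{equation}
where $C$ is an open fundamental cone of a finite reflection group in $O(n-1)$. The trivial group is allowed in both definitions.

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a domain equal to the interior of its closure. Then the following are equivalent:
\begin{enumerate}
\item[{\rm(i)}] The Green function of $\Omega$ is algebraic.
\item[{\rm(ii)}] Either $\Omega$ is M\"obius equivalent to a chamber, or $n$ is even and $\Omega$ is M\"obius equivalent to a rational lune.
\end{enumerate}
\end{theorem}

The Green function of a chamber is the potential of finitely many image charges, and a domain from (ii) has an edge as soon as it has two faces. This gives the following.

\begin{corollary}
Under the hypothesis of Theorem~\ref{main}, if $n$ is odd and $G$ is algebraic, then $G$ is given by the method of images with finitely many images. For every $n\ge3$, balls are the only bounded domains with $C^1$ boundary whose Green function is algebraic.
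\end{corollary}

The search for explicit Green functions goes back to Kelvin. Keller \cite{ke} determined the domains bounded by planes to which the method of images applies. Sommerfeld \cite{so} treated other wedges by means of branched potentials, and the four-dimensional wedge formula is familiar from field theory on a cone (see e.g.\ \cite{do}). So the implication (ii) $\Rightarrow$ (i) is essentially classical. These works describe what particular methods can produce, while Theorem~\ref{main} says that no other method can give a further algebraic Green function.

Converse statements of this kind are known in complex analysis. Bell \cite{be} characterized the finitely connected plane domains whose Green function is the logarithm of a rational function. Algebraicity of the solutions of the planar Dirichlet problem with rational data was studied in \cite{beks}, and the corresponding questions for balls in $\R^n$ in \cite{eks}. Ebenfelt, Xiao and Xu \cite{exx} characterized two-dimensional ball quotients by the algebraicity of the Bergman kernel. We know of no earlier classification of domains with algebraic Green function in any dimension $n\ge3$.

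The proof of (i) $\Rightarrow$ (ii) has two parts. In Section~\ref{s2}, we show that the faces of $\Omega$ are spherical and that the reflections in them generate a finite group. The main part is Section~\ref{s3}, which deals with edges whose angle is not of the form $\pi/m$. Let $z$ be a complex coordinate transversal to such an edge. Regarding $z$ and $\bar z$ as independent variables and letting only $z$ go around zero, we find that a certain Cauchy integral along the circles surrounding the edge is algebraic. We then move these circles until they approach a singularity with a non-integer exponent, where the Cauchy integral has infinitely many branches. For odd $n$, the pole of $G$ is such a singularity. For even $n$, any second edge of the same kind provides one.

Several ingredients are borrowed. The Riccati equation of Section~\ref{s2} is the one satisfied by the logarithmic derivative of the Airy function, and it arises as in Friedlander's model of glancing rays \cite{fr}. The unfolding in Section~\ref{s3} is that of rational billiards \cite{zk}. The monodromy of Cauchy integrals of algebraic functions was studied systematically by Pakovich, Roytvarf and Yomdin \cite{pry}.

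We write $\lambda=(n-2)/2$ everywhere below.

\section{Faces of the domain}\label{s2}

Throughout this section, $G$ is assumed to be algebraic.

\subsection{Algebraic functions and their limits}
Real analytic algebraic functions are also called Nash functions. They are stable under differentiation and composition (see \cite{bcr}, also for the basic properties of semialgebraic sets).

\begin{lemma}\label{lim}
The function $G(\cdot,y)$ is algebraic for every $y\in\Omega$. So is every harmonic function on $\Omega$ which is a locally uniform limit of functions $c_iG(\cdot,y_i)$, $c_i>0$.
\end{lemma}

\begin{proof}
Let $N=\deg P$. Consider the functions $u$ satisfying $Q(x,u(x))=0$ for some non-zero polynomial $Q$ of degree at most $N$. This class is stable under multiplication by non-zero constants. It is also stable under limits, as one sees by normalizing the polynomials $Q$ and passing to a subsequence. Finally, it contains $G(\cdot,y)$ for all $y$ outside a proper algebraic set.
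\end{proof}

Fix $y$ and a relation $Q(x,G(x,y))=0$. Since $G>0$, we may assume that $Q(x,0)\not\equiv0$. Then every regular boundary point lies on $V=\{Q(x,0)=0\}$. The boundary separates each ball centered on it, because $\Omega$ is the interior of its closure. Hence it is not polar in any such ball, and by Kellogg's theorem the regular points are dense in $\partial\Omega$. So $\partial\Omega\subset V$.

It follows that $\Omega\setminus V$ is a union of components of $\R^n\setminus V$, and that $\Omega$ is semialgebraic. A semialgebraic set of dimension at most $n-2$ cannot separate a ball. Therefore $\partial\Omega$ is the closure of a finite union of connected Nash hypersurfaces, each having $\Omega$ locally on exactly one side. We call them the \emph{faces} of $\Omega$.

\subsection{A divergent series}
A formal power series is \emph{D-finite} if it satisfies a non-zero linear differential equation with polynomial coefficients. Equivalently, its coefficients satisfy a non-zero linear recurrence with polynomial coefficients. Algebraic series are D-finite, and so is the coefficientwise product of two D-finite series \cite{st}.

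Define $u_0=1$ and $u_1,u_2,\dots$ by
\begin{equation}\label{rec}
\sum_{i=0}^j u_iu_{j-i}=\frac{4-3j}{2}\,u_{j-1},\qquad j\ge1.
\end{equation}

\begin{lemma}\label{airy}
The series $U(\tau)=\sum u_j\tau^j$ is not D-finite.
\end{lemma}

\begin{proof}
Relation \eqref{rec} means that $3\tau^2U'=2+\tau U-2U^2$. By induction, $U^{(m)}$ is a polynomial in $U$ of degree exactly $m+1$ over $\C(\tau)$. A linear differential equation would therefore make $U$ algebraic, and hence convergent. However, the numbers $v_j=(-1)^{j-1}u_j$ satisfy $v_1=1/4$ and
$$2v_j=\frac{3j-4}{2}\,v_{j-1}+\sum_{i=1}^{j-1}v_iv_{j-i},\qquad j\ge2 .$$
Thus $v_j\ge(3j-4)v_{j-1}/4>0$, and $U$ diverges.
\end{proof}

\subsection{The shape of the faces}

\begin{proposition}\label{umb}
Every face of $\Omega$ lies on a sphere or a hyperplane.
\end{proposition}

\begin{proof}
Since $d=n-1\ge2$, it is enough to show that each point $p$ of a face is umbilical. Suppose that two principal curvatures $\kappa_1,\kappa_2$ at $p$ differ. Choose Nash coordinates $y=(y_1,y_2,y'')\in\R^d$ on the face which agree up to third order with geodesic normal coordinates at $p$, the axes being principal directions.

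\smallskip
\emph{Step 1: an algebraic kernel.}
The Poisson kernel with pole $p$ is algebraic by Lemma~\ref{lim}, and it extends analytically across the face away from $p$. Let $-k(y)$ be its inner normal derivative on the face, multiplied by the density of the surface measure. Then $k$ is algebraic in a punctured neighborhood of $0$.

Take a smooth bounded domain $\Omega'\subset\Omega$ which coincides with $\Omega$ near $p$. The difference of the two Green functions is bounded near $(p,p)$, is harmonic in each variable, and vanishes when either variable is on the face. Hence it is smooth near $(p,p)$. So, up to a smooth function, $k(y)$ is the Schwartz kernel at $(0,y)$ of the Dirichlet-to-Neumann operator of $\Omega'$.

Let $t$ be the distance to the boundary, and write $\Delta=\partial_t^2+e(y,t)\partial_t+\Delta_t$, where $\Delta_t$ is tangential. Denote by $q(y,t,\xi)$ the full symbol of $-\Delta_t$. By \cite[\S1]{lu}, the Dirichlet-to-Neumann operator is a classical pseudodifferential operator with symbol $a(y,0,\xi)$. Here $a\sim\sum_{j\ge0}a_{1-j}(y,t,\xi)$, the term $a_m$ is homogeneous of degree $m$ in $\xi$, $a_1>0$, and
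\begin{equation}\label{ric}
\sum_\alpha\frac{(-i)^{|\alpha|}}{\alpha!}\,\partial_\xi^\alpha a\,\partial_y^\alpha a-\partial_ta-ea=q .
\end{equation}
This equation determines the $a_{1-j}$ successively, through division by $2a_1$. Their Taylor coefficients in $(y,t)$ belong to $\C[\xi,|\xi|^{\pm1}]$.

\smallskip
\emph{Step 2: the lowest weight part of the symbol.}
Put $\eta=y_1+iy_2$, $\zeta=\xi_1+i\xi_2$ and $\rho=|y|$. Say that a function has \emph{frequency} $l$ if it is multiplied by $e^{il\varphi}$ when $\eta$ and $\zeta$ are multiplied by $e^{i\varphi}$. Give $y$ and $t$ the degree $1$ and $\xi$ the degree $-1$. Define the \emph{weight} as twice the degree minus the frequency. Thus
$$\eta,\ \bar\eta,\ y'',\ t,\ \rho;\qquad \zeta,\ \bar\zeta,\ \xi'',\ |\xi|$$
have the weights $1,3,2,2,2$ and $-3,-1,-2,-2$, respectively.

All terms in the Taylor series of $q$ have weight at least $-4$. Since the metric has no terms linear in $y$ at the origin, the only possible terms of weight $-4$ are $|\xi|^2$, $t\zeta^2$ and $\eta^2\zeta^2$. The last one is absent. Indeed, the part of the principal symbol which is quadratic in $y$ is a curvature term, and it vanishes when the complex vectors $y$ and $\xi$ are proportional. The term linear in $t$ is $2t\sum\kappa_i\xi_i^2$. So the part of $q$ of weight $-4$ is
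$$S=|\xi|^2+\kappa t\zeta^2,\qquad \kappa=(\kappa_1-\kappa_2)/2\ne0 .$$

The contractions of $\partial_\xi^\alpha$ with $\partial_y^\alpha$ preserve weights, $\partial_t$ lowers them by $2$, and $e$ has only terms of non-negative weight. By induction on $j$, all terms of $a_{1-j}$ have weight at least $-2$, and the part of weight $-2$ does not depend on $y$. The sum $\tilde a$ of these parts satisfies $\tilde a^2-\partial_t\tilde a=S$. Comparing with \eqref{rec}, we get $\tilde a=\sum u_j(\kappa\zeta^2)^jS^{(1-3j)/2}$. Hence
\begin{equation}\label{top}
a_{1-j}(0,0,\xi)=u_j\kappa^j\zeta^{2j}|\xi|^{1-3j}+(\text{terms of frequency}<2j).
\end{equation}

\smallskip
\emph{Step 3: the lowest weight part of the kernel.}
The kernel $k$ has an asymptotic expansion at $0$. It consists of the Fourier transforms of the terms \eqref{top} and the Taylor series of a smooth function \cite[Ch.~7, \S2]{ta}. For a homogeneous harmonic polynomial $Y$ of degree $l$, the transform of $Y(\xi)|\xi|^{m-l}$ is given by Bochner's formula (\cite[Ch.~IV]{sw}, continued analytically in $m$):
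$$(-i)^l\,2^m\pi^{-d/2}\,\frac{\Gamma((l+d+m)/2)}{\Gamma((l-m)/2)}\;Y(y)\rho^{-d-m-l}.$$
At the poles of the numerator, the constant is replaced by a linear function of $\log\rho$.

The polynomial $\zeta^{2j}$ is harmonic, and a polynomial of degree $j-n$ has only frequencies less than $2j$. So the term of degree $j-n$ in the expansion of $k$ lies in $\C[y,\rho^{\pm1},\log\rho]$ and equals $c_j\eta^{2j}\rho^{-n-j}$ plus terms of frequency less than $2j$, where
$$c_j=2\pi^{-d/2}\Bigl(-\frac\kappa2\Bigr)^j\,\frac{\Gamma((j+n)/2)}{\Gamma((3j-1)/2)}\;u_j .$$
Give $\log\rho$ the weight $0$. Then the lowest weight in the expansion of $k$ is $-2n$, and the corresponding part is
$$\tilde k=\rho^{-n}T(\eta^2/\rho),\qquad T(\tau)=\sum c_j\tau^j .$$

The expansion of $k$ satisfies the same polynomial relation as $k$. Taking the part of lowest weight, we obtain $\sum p_i(y)\tilde k^i=0$. Here the polynomials $p_i$ are not all zero, and all $p_i\rho^{-ni}$ have one and the same weight $w$. Substituting $\bar\eta=(\rho^2-|y''|^2)/\eta$, we can write
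$$p_i\rho^{-ni}=\eta^w q_i(\tau,y''/\rho),\qquad \tau=\eta^2/\rho,$$
with Laurent polynomials $q_i$. Since $\eta$, $\tau$ and the components of $y''/\rho$ are algebraically independent, a generic specialization of $y''/\rho$ shows that $T$ is algebraic over $\C(\tau)$.

The factor $\beta_j$ for which $u_j=\beta_jc_j$ is finite and non-zero, and $\beta_{j+2}/\beta_j$ is a rational function of $j$. Thus $U$ is a coefficientwise product of two D-finite series, contrary to Lemma~\ref{airy}.
\end{proof}

\subsection{The reflection group}
Let $H$ be the group of M\"obius transformations generated by the reflections in the faces of $\Omega$.

\begin{lemma}\label{fin}
The group $H$ is finite.
\end{lemma}

\begin{proof}
Fix $y\in\Omega$, and let $T^r+e_1T^{r-1}+\dots+e_r$ be the minimal polynomial of $g=G(\cdot,y)^2$ over $\C(x)$. If $\gamma$ is the reflection in a face, then $g$ continues across this face and satisfies $|\gamma'(x)|^{n-2}g(\gamma x)=g(x)$ there. The conformal factor $|\gamma'|$ is a rational function. By the uniqueness of the minimal polynomial,
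\begin{equation}\label{inv}
|\gamma'(x)|^{m(n-2)}e_m(\gamma x)=e_m(x),\qquad 1\le m\le r .
\end{equation}
This holds for the generators of $H$, and hence for all $\gamma\in H$.

In a complex neighborhood of $y$, the function $g$ is unbounded along the irreducible cone $Q_y=\{\sum(x_i-y_i)^2=0\}$. So some $e_m$ has a pole along $Q_y$. By \eqref{inv}, it has a pole along $Q_{\gamma y}$ whenever $\gamma y\ne\infty$. Thus the orbit of every $y\in\Omega$ is finite. The lemma follows, since a M\"obius transformation is determined by the images of $n+2$ points in general position.
\end{proof}

A finite M\"obius group fixes a point of the hyperbolic space $\mathbb H^{n+1}$. After a M\"obius transformation, we may therefore assume that $\Omega\subset S^n$, that $H\subset O(n+1)$ is a finite reflection group, and that $\Omega$ is the interior of a union of closed chambers of $H$.

We work on $S^n$ from now on. By \emph{coordinates at $p$} we mean the stereographic coordinates sending $p$ to $0$ and $-p$ to $\infty$. A function $u$ on an open subset of $S^n$ is called \emph{harmonic} if $(1+x\cdot p)^\lambda u$ is harmonic in the coordinates at $p$. This notion does not depend on $p$ and is invariant under $O(n+1)$. We transform the Green function accordingly. It remains algebraic, and its singular part becomes a constant multiple of $(1-x\cdot y)^{-\lambda}$.

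\section{Edges of the domain}\label{s3}

\subsection{Harmonic functions in a wedge}
Write the points of $\R^n$ as $x=(z,s)$, where $z=re^{i\varphi}$ and $s\in\R^{n-2}$. Let $W=\{0<\varphi<\theta\}$ and $\nu=\pi/\theta$. The Dirichlet heat kernel of the plane sector of angle $\theta$ is (see \cite[Ch.~XIV]{cj})
$$\frac1{\theta t}\,e^{-(r^2+r'^2)/4t}\sum_{j\ge1}I_{j\nu}\Bigl(\frac{rr'}{2t}\Bigr)\sin j\nu\varphi\,\sin j\nu\varphi' .$$
Multiply it by the heat kernel of $\R^{n-2}$, expand the Bessel functions, and integrate in $t$. With $Q=r^2+r'^2+|s-s'|^2$, this gives the Green function of $W$ for $2rr'<Q$:
\begin{equation}\label{GW}
G_W=\frac{1}{\theta\pi^\lambda}\sum_{j\ge1,\;l\ge0}
\frac{\Gamma(\lambda+j\nu+2l)}{l!\,\Gamma(j\nu+l+1)}\,
\frac{(rr')^{j\nu+2l}}{Q^{\lambda+j\nu+2l}}\,\sin j\nu\varphi\,\sin j\nu\varphi' .
\end{equation}
The coefficients grow at most exponentially in $j\nu+2l$.

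\begin{lemma}\label{exp}
Let $u$ be harmonic in $W\cap\{|x|<1\}$, with $|u|\le1$ and $u=0$ on the two faces. Then near the origin
\begin{equation}\label{ser}
u=\sum_{j\ge1}\bigl(z^{j\nu}-\bar z^{j\nu}\bigr)\,h_j(z\bar z,s),
\end{equation}
where the $h_j$ are holomorphic and satisfy $|h_j|\le A^j$ in a neighborhood of $0\in\C^{n-1}$. The neighborhoods and the constant $A$ depend only on $n$ and $\theta$. In particular, $u=O(r^\nu)$ uniformly.
\end{lemma}

\begin{proof}
Take a smooth cut-off function $\chi$ supported in $|x|<1$ and equal to $1$ for $|x|\le1/2$. The edge has zero capacity, so the Caccioppoli inequality shows that $\chi u\in H^1_0(W)$ and that $f=-\Delta(\chi u)$ has uniformly bounded norm in $L^2(W)$. Hence $\chi u=\int G_W(\cdot,y)f(y)\,dy$. On the support of $f$ we have $1/2\le|y|\le1$, so $\operatorname{Re}Q\ge1/8$ for all small complex $r^2$ and $s$. It remains to integrate \eqref{GW} termwise.
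\end{proof}

We return to the domain $\Omega\subset S^n$ with algebraic Green function. An \emph{edge} is an $(n-2)$-sphere which is the intersection of two mirrors of $H$. Let $Z$ be the union of all intersections of mirrors of codimension at least three.

Let $p\notin Z$ be a point of an edge. The chambers adjacent to $p$ form a cycle. If $p\in\partial\Omega$, then in the coordinates at $p$ the domain $\Omega$ coincides near $0$ with a disjoint union of wedges. We call them the \emph{sectors} at $p$. Their angles $\theta$ lie in $\pi\Q\cap(0,2\pi)$, and $\pi/\theta$ is called the \emph{exponent} of the sector.

Consider a function defined near $p$ on a chamber adjacent to $p$. We call it \emph{tame at $p$} if, in the coordinates $(z,s)$ at $p$, it is the restriction to $w=\bar z$ of a holomorphic function of $(\log z,\log w,s)$, defined for all sufficiently small $|z|$, $|w|$, $|s|$. The functions \eqref{ser} are tame, and so are the functions analytic at $p$.

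\begin{lemma}\label{mar}
Let $W$ be a sector at $p$ with exponent $\mu$. There is an algebraic harmonic function $K$ on $\Omega$ with the following properties. It vanishes on the faces and is bounded outside any neighborhood of $p$ in $W$. In $W$ near $p$, it has the form
\begin{equation}\label{K}
K=(1-x\cdot p)^{-\lambda-\mu}\,(1+x\cdot p)^{\mu}\,r^\mu\sin\mu\varphi+(\text{a tame function}).
\end{equation}
\end{lemma}

\begin{proof}
We use the coordinates at $p$ and Euclidean Green functions. Let $B$ be a small ball centered at $0$, and let $y_\varepsilon=(\varepsilon e^{i\theta/2},0)$. Lemma~\ref{exp}, applied in the second variable, shows that $G(x,y_\varepsilon)$ and $G_W(x,y_\varepsilon)$ are $O(\varepsilon^\mu)$ uniformly for $x\in W\cap\partial B$. By the maximum principle,
\begin{align*}
G(x,y_\varepsilon)&=O(\varepsilon^\mu|x|^{-2\lambda})&&\text{in }\Omega\setminus(W\cap B),\\
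(G-G_W)(x,y_\varepsilon)&=O(\varepsilon^\mu)&&\text{in }W\cap B .
\end{align*}
By \eqref{GW}, $\varepsilon^{-\mu}G_W(x,y_\varepsilon)$ tends to $c\,|x|^{-2\lambda-2\mu}r^\mu\sin\mu\varphi$, where $c>0$.

Let $K$ be a subsequential limit of $c^{-1}\varepsilon^{-\mu}G(\cdot,y_\varepsilon)$. It is algebraic by Lemma~\ref{lim}. It vanishes on the faces, since by reflection the convergence extends across them. The bounded remainder in $W\cap B$ is tame by Lemma~\ref{exp}. The square of the Euclidean norm equals $(1-x\cdot p)/(1+x\cdot p)$ on the sphere, so multiplication by $(1+x\cdot p)^{-\lambda}$ gives \eqref{K}.
\end{proof}

\subsection{The unfolding}
Put $X=S^n\setminus Z$. This manifold is simply connected. A \emph{cell} is a pair $(C,\gamma)$, where $C$ is a chamber, $\gamma\in H$, and $\gamma C\subset\Omega$. We regard it as a copy of $\overline C\cap X$. If $\sigma$ is the reflection in a wall of $C$, we glue $(C,\gamma)$ along this wall to
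$$(\sigma C,\gamma)\quad\text{if }\gamma\sigma C\subset\Omega,\qquad\text{and to}\quad(\sigma C,\gamma\sigma)\quad\text{otherwise.}$$
The result is a finite covering $\Pi:M\to X$ which can branch only over the edges. Its degree is the number of chambers in $\Omega$. The space $M$ is connected, because $\Omega$ is connected and $H$ is generated by the reflections in the faces. The group $H$ acts on $M$ by $g(C,\gamma)=(gC,\gamma g^{-1})$.

The \emph{folding map} $M\to\overline\Omega$ is given on $(C,\gamma)$ by $x\mapsto\gamma x$. Consider a point of $M$ over an edge, and rotate a nearby point around that edge. The folded point either turns around inside $\Omega$, or moves back and forth in a sector of angle $\theta$ with period $2\theta$. Hence the branch points of $M$ are exactly the points corresponding to sectors with non-integer exponents. Let $M^\circ$ be the complement of the branch locus.

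Let $u$ be one of the functions $G(\cdot,y)$, or a function $K$ from Lemma~\ref{mar} with $\mu\notin\Z$. Define
$$\hat u(x)=\det\gamma\cdot u(\gamma x)\quad\text{on the cell }(C,\gamma).$$
By the reflection principle, and because the edges are removable for bounded harmonic functions, $\hat u$ is harmonic on $M^\circ$ outside a finite set.

\subsection{Rotation around a branched edge}

\begin{proposition}\label{key}
Suppose that $M$ has a branch point over an edge $E$. Then $n$ is even, and all branch points of $M$ lie over $E$.
\end{proposition}

\begin{proof}
Assume the contrary: either $n$ is odd, or $n$ is even and some branch point does not lie over $E$. Write $\R^{n+1}=\C\times\R^{n-1}$ so that $E$ lies in the second factor, and let $R_\varphi$ be the rotation of the first factor by the angle $\varphi$. These rotations lift to a local flow on $M^\circ$, which we denote by the same symbol.

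\smallskip
\emph{Step 1: a family of closed orbits.}
Let $b>1$ be the local degree of $\Pi$ at the given branch point $\hat e$. Consider the points of $M^\circ\setminus\Pi^{-1}(E)$ whose orbits are defined for all $\varphi$ and are $2\pi b$-periodic. They form an open set, because $\Pi$ is a local homeomorphism on $M^\circ$. This set contains all points near $\hat e$ which are not over $E$. Let $\cU$ be its component containing these points.

The map $R_{2\pi}:\cU\to\cU$ covers the identity, so its fixed set is open and closed. It has no fixed points near $\hat e$. Therefore
\begin{equation}\label{free}
R_{2\pi}x\ne x\quad\text{for all }x\in\cU .
\end{equation}

We claim that, for even $n$, the closure $\overline\cU$ contains a branch point which is not over $E$. Suppose that it does not. Let $Y\subset S^n$ be the union of $E$ and of all orbits meeting $Z$. This is a closed semialgebraic set of codimension at least two. If $x\in\overline\cU$ and $\Pi(x)\notin Y$, then the part of $\overline\cU$ lying over the orbit of $\Pi(x)$ is a compact invariant subset of $M^\circ$. So the orbit of $x$ is defined for all $\varphi$. It is periodic by continuity, whence $x\in\cU$. Thus $\cU$ meets the connected dense set $M^\circ\setminus\Pi^{-1}(Y)$ in an open and closed subset. It follows that $\overline\cU=M$, which does contain a branch point not over $E$. This contradiction proves the claim.

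\smallskip
\emph{Step 2: a singularity with a non-integer exponent.}
For even $n$, let $\hat p$ be a branch point provided by the claim. For odd $n$, let $\hat p\in\cU$ be an interior point of a cell. Put $p=\Pi(\hat p)\notin E$.

There are finitely many cells, so there is an open set $O\subset\cU$ accumulating at $\hat p$ such that each of $O$ and $R_{2\pi}O$ lies in the interior of a single cell. Moving the whole configuration by an element of $H$, we may assume that these cells are $(C,\id)$ and $(C,\gamma)$. By \eqref{free}, $\gamma\ne\id$.

For odd $n$, put $u=G(\cdot,p)$ and $a=\lambda$. For even $n$, let $W$ be the sector at $p$ containing $C$ near $p$, and let $\mu\notin\Z$ be its exponent. In this case let $u=K$ be given by Lemma~\ref{mar}, and put $a=\lambda+\mu$. In both cases $a\notin\Z$.

For odd $n$, we remove from $\cU$ and $O$ the finitely many orbits through the poles of $\hat u$. This leaves $\cU$ connected, since $n\ge3$. The function
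$$D(x)=\hat u(R_{2\pi}x)-\hat u(x)$$
is then real analytic on $\cU$. On $O$ it equals $\det\gamma\cdot u(\gamma x)-u(x)$. We claim that, on $O$ near $\hat p$,
\begin{equation}\label{D}
D=k+h,\qquad k=(1-x\cdot p)^{-a}k_0,\qquad k_0\not\equiv0,
\end{equation}
where $k_0$ and $h$ are analytic at $p$ for odd $n$, and tame at $p$ for even $n$.

For odd $n$ this is clear, because $p$ is interior to $C$ and so $\gamma p\ne p$. Let $n$ be even. If $\gamma p\ne p$, or if $\gamma C$ belongs to another sector at $p$, then $u(\gamma x)$ is tame by Lemma~\ref{exp}, and \eqref{D} follows from \eqref{K}. Otherwise $\gamma$ belongs to the dihedral stabilizer of $p$. If $\psi\in(0,\pi/\mu)$ denotes the angular coordinate in $W$, then \eqref{D} holds with
$$k_0=(1+x\cdot p)^\mu r^\mu\bigl(\det\gamma\cdot\sin\mu\psi(\gamma x)-\sin\mu\psi(x)\bigr).$$
Both sines are positive, so $k_0\not\equiv0$ if $\gamma$ is a reflection. If $\gamma$ is a rotation, then $\psi(\gamma x)=\psi(x)+c$ with $0<|c|<\pi/\mu$, and again $k_0\not\equiv0$.

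\smallskip
\emph{Step 3: the Cauchy integral of $D$ is algebraic.}
Expand $D$ in a Fourier series on each orbit, and write $D=D_++D_-$, where $D_+$ is the part with positive frequencies. The Fourier coefficients are analytic in the transversal variables and decay exponentially, locally uniformly in a complex neighborhood. Hence $D_+$ is real analytic on $\cU$. On each orbit, $D_+$ extends holomorphically to $\operatorname{Im}\varphi\ge0$, and $D_-$ to $\operatorname{Im}\varphi\le0$.

Move $\hat e$ slightly along the branch locus, so that $e=\Pi(\hat e)\notin Hp$. Use the coordinates $(z,s)$ at $e$, in which $R_\varphi$ is the multiplication of $z$ by $e^{i\varphi}$. We omit the factor $(1+x\cdot e)^{\lambda}$, which is algebraic and invariant under $R_\varphi$. By Lemma~\ref{exp}, near $\hat e$ the function $\hat u$ is the restriction to $w=\bar z$ of
$$F(z,w,s)=\sum_{j\ge1}(z^{j\nu}-w^{j\nu})\,h_j(zw,s).$$
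The polynomial relation satisfied by $u$ persists for $F$, with $z$ and $w$ independent. The map $R_{2\pi}$ multiplies $z^{j\nu}$ by $e^{2\pi ij\nu}$ and $w^{j\nu}$ by $e^{-2\pi ij\nu}$. Consequently,
$$D_+=\sum_{j\ge1}(e^{2\pi ij\nu}-1)z^{j\nu}h_j(zw,s)=F(e^{2\pi i}z,w,s)-F(z,w,s).$$
This is the difference of two branches of an algebraic function. So $D_+$ is algebraic near $\hat e$, and by analytic continuation it satisfies the same relation on all of $\cU$.

\smallskip
\emph{Step 4: the Cauchy integral has infinitely many branches.}
Choose $x_0\in O$ close to $\hat p$, and consider its complexified orbit $x(\varphi)=R_\varphi\Pi(x_0)$, $\varphi\in\C$. For generic $x_0$, the following three conditions hold.
\begin{enumerate}
\item[(a)] The relation for $D_+$ does not vanish identically on the orbit.
\item[(b)] The real orbit does not pass through $p$.
\item[(c)] For even $n$, the complex orbit avoids the set $\{x\cdot p=1,\ zw=0\}$, where $z$ and $w$ now denote the complexified coordinates at $p$.
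\end{enumerate}
For (c), note that this set has complex dimension $n-2$, while the orbits are parametrized by their projections to $\C^{n-1}$.

Since $p\notin E$, condition (b) gives
$$1-x(\varphi)\cdot p=\alpha-\beta\cos(\varphi-\varphi_0),\qquad\alpha>\beta>0 .$$
This function has simple zeros $\varphi_\pm=\varphi_0\pm i\delta$, $\delta>0$, which tend to $0$ as $x_0\to\hat p$. We may thus assume that they lie in a disc around $0$ in which the germs of $k_0$ and $h$ continue along every path avoiding the zeros of $zw$. For odd $n$, there is nothing to avoid.

Let $\ell_\pm$ be a loop in this disc, based at $0$ and otherwise contained in the half-plane $\pm\operatorname{Im}\varphi>0$, of the following form. It runs along such a path to a point near $\varphi_\pm$, goes once counterclockwise around a small circle centered at $\varphi_\pm$, and returns along the same path. By (c), both loops leave $k_0$ and $h$ unchanged. So both multiply $k$ by $\omega=e^{-2\pi ia}\ne1$.

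The loop $\ell_+$ leaves $D_+$ unchanged. The loop $\ell_-$ leaves $D_-$ unchanged, so it sends $D_+=k+h-D_-$ to $D_++(\omega-1)k$. Hence continuation along $\ell_-$ and then along $\ell_+^{-1}$ acts by
$$D_++ck\ \longmapsto\ D_++(c+1-\omega^{-1})\,k,\qquad c\in\C .$$
For generic $x_0$ the germ $k$ is not zero. Repeating this continuation, we obtain infinitely many distinct germs of $D_+$ at $\varphi=0$, which contradicts (a).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Assume (i), and normalize $\Omega$ as at the end of Section~\ref{s2}. If $\Pi$ is unbranched, then it has degree one, because $M$ is connected and $X$ is simply connected. In this case $\Omega$ is a chamber.

Otherwise, by Proposition~\ref{key}, $n$ is even and $\Pi$ branches over a single edge $E$. Since $H$ acts on $M$, this edge is $H$-invariant. So $H$ preserves the splitting $\R^{n+1}=\C\times\R^{n-1}$, and each reflection acts on one of the two factors. Thus $H=H_1\times H_2$, where $H_1$ is dihedral, and the cone over each chamber is the product of a plane sector and a fundamental cone of $H_2$.

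Over $X\setminus E$, the covering $\Pi$ is connected and unbranched. The group $\pi_1(X\setminus E)=\pi_1(S^n\setminus E)$ is generated by the circle $\varphi\mapsto(e^{i\varphi}z,s)$, where $(z,s)$ is any point of a chamber contained in $\Omega$. Hence the lift of this circle, traversed repeatedly, visits all points over $(z,s)$. Its image under the folding map therefore meets all chambers of $\Omega$. On the other hand, the circle crosses only mirrors of $H_1$, so this image is a connected subset of the same circle. It is not the whole circle, since there is a branch point over $E$. So $\Omega$ has the form \eqref{lune}, and (ii) is proved.

Conversely, the Green function of a chamber of a finite reflection group $H$ is a constant multiple of
$$\sum_{\gamma\in H}\det\gamma\cdot(1-x\cdot\gamma y)^{-\lambda},$$
and so is algebraic.

Finally, let $n$ be even and let $\nu=\pi/\theta$ be rational. For $\lambda=1$, the sum over $l$ in \eqref{GW} is evaluated by the identity
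$$\sum_{l\ge0}\binom{j\nu+2l}{l}\tau^{j\nu+2l}=\frac{1}{\sqrt{1-4\tau^2}}\Bigl(\frac{1-\sqrt{1-4\tau^2}}{2\tau}\Bigr)^{j\nu},\qquad\tau=\frac{rr'}Q .$$
The remaining sum over $j$ is a combination of four geometric series whose ratios are algebraic functions. Thus $G_W$ is algebraic for $\lambda=1$. The passage from $\lambda$ to $\lambda+1$ amounts to applying $-\pi^{-1}\partial/\partial Q$, so $G_W$ is algebraic for every even $n$.

The lune \eqref{lune} with $C=\R^{n-1}$ is M\"obius equivalent to $W$, so its Green function $G_0$ is algebraic. If $C$ is a fundamental cone of a finite reflection group $H_2\subset O(n-1)$, then the Green function of \eqref{lune} is $\sum_{\gamma\in H_2}\det\gamma\cdot G_0(x,\gamma y)$, which is algebraic as well. \qed

\medskip
The last computation also applies to $\theta=2\pi$. For even $n$, the complement of a closed half-hyperplane therefore has an algebraic Green function, and the hypothesis on $\Omega$ in Theorem~\ref{main} cannot simply be dropped. We do not classify domains with slits.

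\end{document}
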